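# Local Conformal Rigidity and Smooth Flexibility of Hedgehogs

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Biswas showed that a conformal map which preserves a nonlinearizable hedgehog, and is tangent to the identity at the indifferent fixed point, is the identity. We prove this at every point of the hedgehog, for maps defined only near that point. More precisely, the indifferent fixed point is the only point at which a hedgehog has infinitely many local conformal symmetries. Hence the hedgehog determines the fixed point, and the rotation number together with the conformal class of the unmarked hedgehog is a complete conjugacy invariant. We also show that "conformal" cannot be weakened to "smooth, and conformal to infinite order on the hedgehog": every nonlinearizable germ is conjugate by such maps to uncountably many holomorphically distinct germs. In particular every nonlinearizable germ has nontrivial quasiconformal deformations, which answers a question of Biswas.*

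*AMS Subject Classification: 37F50*

## 1. Introduction.

Let $f(z)=e^{2\pi i\alpha}z+O(z^2)$ be a holomorphic germ with $\alpha$ irrational. It is always formally conjugate to its linear part, and it is called *linearizable* if the conjugacy converges. Siegel [Si] proved convergence for Diophantine $\alpha$. Brjuno weakened the arithmetic condition, and Yoccoz [Yo1] showed that every other $\alpha$ occurs for some nonlinearizable germ. This article is about nonlinearizable germs, with no further assumption on $\alpha$.

Pérez-Marco [PM1] discovered that such a germ has nontrivial invariant continua through the fixed point, its *hedgehogs*. Using quasi-invariant curves, he proved that the dynamics on a hedgehog is uniformly recurrent ([PM2], [PM3], [PM4]) and, recently, that it is uniquely ergodic [PM5].

Biswas [Bi1] showed that the dynamics can be recovered from the hedgehog. His main theorem says that a map $T(z)=z+O(z^2)$, univalent near a hedgehog $K$ and leaving $K$ forward or backward invariant, is the identity. He deduced that nonlinearizable germs with the same fixed point and a common hedgehog commute. He also deduced that, when the rotation numbers agree, a conformal equivalence of hedgehogs matching the fixed points is a conjugacy. As far as we know these are still the strongest results on conformal symmetries of general hedgehogs. They all take the fixed point as given, because the proof compares $f$ with a rotation near that point.

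We remove this restriction. Let $x$ be *any* point of $K$, and let $T$ be a holomorphic germ fixing $x$, with $|T'(x)|\ge1$, which sends the points of $K$ near $x$ into $K$. We prove that $T$ commutes with $f$ if $x=0$, and that $T$ has finite order, bounded by an absolute constant, if $x\neq0$ (Theorem 3.1). The case $x=0$, $T'(0)=1$ contains the theorem of [Bi1]. It follows that the fixed point can be recognized from the local conformal geometry of $K$, so the hypotheses on fixed points in the results above can be dropped. The classification also extends to branched maps (Theorems 3.8 and 3.9).

Away from $0$ there is no rotation to compare with. We use instead that suitable iterates of $f$ look like small translations near $x$. This shows that some blow-up of $K$ at $x$ contains a half-plane (Proposition 3.3), even though $K$ may have Hausdorff dimension one [Bi3]. An additional symmetry of infinite order would force $K$ either to have interior or to have holes at all places and scales in some disk, and both are impossible.

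In [Bi1] Biswas asks for an intrinsic conformal structure on hedgehogs that characterizes conformal equivalence. A natural candidate is given by the smooth maps whose $\bar\partial$-derivative vanishes to infinite order on $K$. We show that this candidate fails for every hedgehog: such maps conjugate $f$ to uncountably many germs, no two holomorphically conjugate (Theorem 3.10). This contrasts with the parabolic case, where orientation-preserving smooth conjugacies are holomorphic [Ma-Ra]. Whether nonlinearizable germs have nontrivial quasiconformal deformations was asked in [Bi2], and answered there for germs whose fixed point is accumulated by repelling cycles. Theorem 3.10 answers it for all of them.

Two questions are left open here. We do not know whether nontrivial symmetries of finite order actually occur at points $x\ne0$. Nor do we know whether a contracting germ can map a piece of $K$ strictly into itself.

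## 2. Preliminaries.

We write $D(a,r)$ for an open disk, $\mathbb D=D(0,1)$, and $\mathbb H$ for the upper half-plane. Throughout, $f$ is a nonlinearizable germ with irrational rotation number $\alpha$. Its fixed point is $0$ unless stated otherwise.

**Definition 2.1 (Hedgehog).** A *hedgehog* of $f$ is a compact connected set $K\supsetneq\{0\}$ with connected complement, such that $f$ is univalent near $K$ and $f(K)=K$.

Let $\psi:\hat{\mathbb C}\setminus\overline{\mathbb D}\to\hat{\mathbb C}\setminus K$ be a Riemann map fixing $\infty$. Then $\Psi(w)=\psi(e^{-2\pi iw})$ is a universal covering $\mathbb H\to\mathbb C\setminus K$ with deck group $\mathbb Z$.

**Theorem 2.2 ([PM1]).**

*(a) Let $U\ni0$ be a Jordan domain with $C^1$ boundary such that $f^{\pm1}$ are univalent near $\overline U$. Then $\overline U$ contains a hedgehog which meets $\partial U$.*

*(b) For a hedgehog $K$ there is a lift $F$ of an analytic circle diffeomorphism, with rotation number $\beta\equiv-\alpha \pmod 1$, such that $f\circ\Psi=\Psi\circ F$ on a thin strip above $\mathbb R$.*

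*(c) For harmonic measure, almost every point of $\partial K$ has an orbit $(f^j(z))_{j\in\mathbb Z}$ which is dense in $\partial K$.*

Let $p_n/q_n$ be the convergents of $\beta$. Put $F_n=F^{q_n}-p_n$ and $m_n(t)=F_n(t)-t$ for $t\in\mathbb R$. The function $m_n$ is periodic and has no zeros. Its mean for the invariant measure $\nu$ of the circle map is $q_n\beta-p_n$.

**Theorem 2.3 (Denjoy, Herman, Yoccoz; see [He] and [Yo2, §3]).**

*(a) There is $C$ such that $(F^j)'(t)\,|m_n(t)|\le C\,|m_n(F^j(t))|$ for all $n$, all $t$ and $0\le j\le q_n$.*

*(b) If $u$ is periodic and of bounded variation, then $\big|\sum_{j<q_n}u(F^j(t))-q_n\int u\,d\nu\big|\le \operatorname{Var}u$.*

*(c) $\|m_n'\|_\infty\to0$.*

Let $\chi(z)=z+\cdots$ be the formal series with $\chi^{-1}\circ f\circ\chi(z)=e^{2\pi i\alpha}z$.

**Lemma 2.4.** *A germ $T$ fixing $0$, with multiplier $c\ne0$, commutes with $f$ if and only if $T=\chi(c\,\chi^{-1})$ as formal series. In that case $|c|=1$.*

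**Proof:** Only linear series commute with an irrational rotation. If $|c|\ne1$, the Koenigs coordinate of $T$ would linearize $f$. $\diamond$

**Definition 2.5 ($E$-maps, Zooms, Limit Maps).** Let $E$ be the image of $K$ under a complex affine map. An *$E$-map* is a univalent map $S$ on an open set $V$ with $S(E\cap V)\subset E$.

A *zoom* is a sequence $A_n(z)=(z-c_n)/s_n$, with $s_n\in\mathbb C^*$ tending to $0$, such that the sets $E_n=A_n(K)$ converge to a closed set $L\ni0$. Convergence means that $d(\cdot,E_n)\to d(\cdot,L)$ pointwise. The zoom is *centered at $x$* if $c_n=x$ for all $n$.

A univalent map on an open set $W$ is a *limit map* of the zoom if it is a locally uniform limit of $E_n$-maps whose domains eventually contain each compact subset of $W$.

If $d(0,E_n)\to0$, convergence of $E_n$ can always be arranged by passing to a subsequence. Limit maps send points of $L$ into $L$. Compositions of limit maps are limit maps, and by a diagonal argument so are their univalent locally uniform limits.

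We also use the convergence of Euler's method in the following form. Suppose $E_n$-maps satisfy
$$T_n(z)=z+\eta_n\,(Y(z)+o(1)),\qquad \eta_n\to0^+,\tag{1}$$
locally uniformly on $\mathbb C$. Then for $t\ge0$ the iterates $T_n^{\lfloor t/\eta_n\rfloor}$ converge to the time-$t$ map $Y^t$ of the vector field $Y$, where it is defined. So $Y^t$ is a limit map.

## 3. Results.

Our main result is the following.

**Theorem 3.1.** *There is an absolute constant $m_0$ with the following property. Let $K$ be a hedgehog of a nonlinearizable germ $f$, and let $x\in K$. Let $T$ be a holomorphic germ with $T(x)=x$ and $|T'(x)|\ge1$, such that $T(K\cap V)\subset K$ for some neighbourhood $V$ of $x$. Then $|T'(x)|=1$, and:*

*(a) if $x=0$, then $T$ commutes with $f$;*

*(b) if $x\ne0$, then $T$ has finite order at most $m_0$.*

*In particular, if $T'(x)=1$ then $T$ is the identity.*

The proof begins with a variant of Pérez-Marco's quasi-invariant curves. We follow only $q_n$ iterates, and only for those $n$ with $q_{n+1}\gg q_n$. This lets us place the curves far enough from $K$ to control derivatives. The last sentence of the Lemma, and the absence of nonzero periodic points in $K$, are due to Pérez-Marco ([PM2], [PM5]).

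**Lemma 3.2.** *Along a subsequence of $n$ there are numbers $\delta_n\to0^+$ and Jordan domains $\Omega_n\supset K$, eventually contained in any neighbourhood of $K$, such that $h_n=f^{q_n}$ is univalent near $\overline{\Omega_n}$ and:*

*(a) $|h_n'-1|\le\delta_n^2$ on $\Omega_n$;*

*(b) $|h_n(x)-x|\le2\delta_n^2\,d(x,\partial\Omega_n)$ for $x\in K$;*

*(c) $0$ is the only fixed point of $h_n$ in $\Omega_n$.*

*Consequently $h_n^{\pm1}\to\mathrm{id}$ uniformly on $K$, and $K$ has empty interior.*

**Proof:** By Siegel's theorem $\beta$ is not of bounded type, so $q_n/q_{n+1}\to0$ along a subsequence. We restrict to it. Theorem 2.3(b) with $u=m_n$ gives
$$\sum_{j<q_n}|m_n(F^j(t))|\le q_n/q_{n+1}+\|m_n'\|_\infty\to0 .$$
By Theorem 2.3(a),
$$\sigma_n:=\sup_t\ |m_n(t)|\sum_{j=0}^{q_n}(F^j)'(t)\to0 .$$
Choose $\ell_n\to\infty$ so slowly that $\ell_n^2\sigma_n\to0$ and $\ell_n\|m_n'\|_\infty\to0$. Let $B_n(t)=D(t,2\ell_n|m_n(t)|)$. Fix a strip around $\mathbb R$ on which $|F''/F'|\le C_0$ and on whose upper half Theorem 2.2(b) holds.

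We claim that for large $n$ and $j\le q_n$, the map $F^j$ is defined on $B_n(t)$ and
$$|F^j(w)-F^j(t)|\le2(F^j)'(t)\,|w-t| .$$
Suppose this holds for all $i<j$. Then $\sum_{i<j}|F^i(w)-F^i(t)|\le4\ell_n\sigma_n$. So these iterates lie in the strip, and
$$\left|\log\frac{(F^j)'(w)}{(F^j)'(t)}\right|\le4C_0\ell_n\sigma_n\le\log2 .$$
Integration proves the claim for $j$. Taking $j=q_n$ we obtain, uniformly in $t$ and in $w\in B_n(t)$,
$$F_n'(w)=1+o(1/\ell_n),\qquad F_n(w)=w+m_n(t)(1+o(1)).\tag{2}$$

Define
$$\Omega_n=K\cup\Psi(\{t+iy:0<y<\ell_n|m_n(t)|\}).$$
This is a Jordan domain, and it shrinks to $K$ because $\ell_n|m_n|\le\ell_n\sigma_n\to0$. By the claim, the first $q_n$ iterates of $\overline{\Omega_n}$ stay close to $K$. So $h_n$ is univalent near $\overline{\Omega_n}$, and $h_n\circ\Psi=\Psi\circ F_n$ on $B_n(t)\cap\mathbb H$.

Let $z=\Psi(w)\in\partial\Omega_n$, with $w=t+iy$ and $y=\ell_n|m_n(t)|$. On $D(w,y)$ the map $\Psi$ is univalent and omits $K$, and $|F_n(w)-w|=o(y)$. Koebe's theorems and (2) give, uniformly on $\partial\Omega_n$,
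$$h_n'(z)=1+o(1),\qquad h_n(z)-z=\Psi'(w)\,m_n(t)(1+o(1))=o(d(z,K)).\tag{3}$$
Choose $\delta_n\to0^+$ such that $|h_n'-1|\le\delta_n^2$ and $|h_n(z)-z|\le\delta_n^2d(z,K)$ on $\partial\Omega_n$. The maximum principle gives (a). Integrating $h_n'-1$ from $x$ to a nearest point of $\partial\Omega_n$ gives (b).

With $\zeta=e^{-2\pi iw}$ we have $\Psi'(w)=-2\pi i\zeta\psi'(\zeta)$, and $\psi'$ has no zero or pole in $\hat{\mathbb C}\setminus\overline{\mathbb D}$. By (3), $h_n(z)-z$ winds once around $0$ along $\partial\Omega_n$. This proves (c).

By (b) and $h_n(K)=K$, we have $h_n^{\pm1}\to\mathrm{id}$ on $K$. So any component $W$ of the interior of $K$ is periodic, and its period $q$ divides $q_n$ for large $n$. The domain $W$ is simply connected, and a subsequence of the iterates of its automorphism $f^q$ tends to the identity. Hence $f^q$ has a fixed point in $W$, which is $0$ by (c). Then $f(W)=W$ and $f$ is linearizable, a contradiction. $\diamond$

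**Proposition 3.3.** *(a) For any $s_n\to0$, the maps $A_n(z)=z/s_n$ form a zoom with $L=\mathbb C$, and all rotations about $0$ are limit maps.*

*(b) If $x\in K\setminus\{0\}$, there is a zoom centered at $x$ for which all real translations are limit maps and $L$ contains the closed upper or lower half-plane.*

**Proof:** (a) The maps $A_nfA_n^{-1}$ converge to an irrational rotation, and its powers approximate all rotations. So any subsequential limit of $E_n$ is rotation invariant. It meets every circle about $0$ because $K$ is connected. Hence it is $\mathbb C$.

(b) Put $s_n=(h_n(x)-x)/\delta_n$, which is nonzero by Lemma 3.2(c). By Lemma 3.2(b), $|s_n|\le2\delta_n\,d(x,\partial\Omega_n)$. So $s_n\to0$, and $A_n(\Omega_n)\supset D(0,1/(2\delta_n))$ for $A_n(z)=(z-x)/s_n$. On this disk Lemma 3.2(a) gives
$$A_nh_nA_n^{-1}(z)=z+\delta_n+O(\delta_n^2|z|).\tag{4}$$
Pass to a subsequence along which $E_n\to L$ and $m_n$ has a fixed sign $\varsigma$. The maps (4) and their inverses are $E_n$-maps of the form (1) with $Y=\pm1$. So real translations are limit maps.

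Let $a\notin L$. We show that $\varsigma\operatorname{Im}a>0$, which proves (b). For large $n$ we can write $A_n^{-1}(a)=\Psi(t_n+iy_n)$ with $0<y_n<\ell_n|m_n(t_n)|$. Put
$$\Phi_n(u)=A_n\Psi(t_n+y_nu).$$
This is a covering $\mathbb H\to\mathbb C\setminus E_n$ with $\Phi_n(i)=a$. It is univalent on the half-strip $|\operatorname{Re}u|<1/(2y_n)$, and $y_n\to0$. By the Koebe one-quarter theorem and the Schwarz lemma, $|\Phi_n'(i)|$ is comparable to $d(a,E_n)$, which tends to $d(a,L)>0$. So a subsequence converges to a univalent map $\Phi$ on $\mathbb H$. By Hurwitz's theorem $\Phi$ omits $0$.

Let $\kappa_n=m_n(t_n)/y_n$. For $|u-i|<1/2$, formulas (2) and (4) give
$$\Phi_n\big(u+\kappa_n(1+o(1))\big)=\Phi_n(u)+\delta_n(1+o(1)).\tag{5}$$
Take $u=i$. The argument on the left lies in the half-strip of univalence, since $m_n\to0$, and its image tends to $a$. Hence $\kappa_n\to0$.

Now (5) shows that $\Phi'(u)=\lim\delta_n/\kappa_n$ for $|u-i|<1/2$. So $\Phi$ is affine, with real derivative of sign $\varsigma$. Its image contains $\{\varsigma\operatorname{Im}z\ge\varsigma\operatorname{Im}a\}$ and omits $0$. Thus $\varsigma\operatorname{Im}a>0$. $\diamond$

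The next two lemmas use only two properties of $K$: it has empty interior, and at each of its points there is a zoom whose limit set has nonempty interior.

**Lemma 3.4.** *Let $E$ be an affine image of $K$ which meets $\mathbb D$, and let $D$ be an open disk containing $\overline{\mathbb D}$. Let $U_1,\dots,U_m:D\to D$ be univalent, with $|U_i'|\le\kappa<1$ and $\mathbb D\subset\bigcup_iU_i(\mathbb D)$. Then the $U_i$ are not all $E$-maps, and the $U_i^{-1}$ are not all $E$-maps.*

**Proof:** Given $z=z_0\in\mathbb D$, choose indices $i_k$ and points $z_k\in\mathbb D$ with $z_{k-1}=U_{i_k}(z_k)$. Put $W_k=U_{i_1}\circ\dots\circ U_{i_k}$, so that $W_k(z_k)=z$.

Suppose the $U_i$ are $E$-maps, and take $y\in E\cap\mathbb D$. Then $W_k(y)\in E$ and $|W_k(y)-z|\le2\kappa^k$. So $\mathbb D\subset E$, which is impossible.

Suppose the $U_i^{-1}$ are $E$-maps, and fix a disk $B\subset\mathbb D\setminus E$. Then $W_k(B)$ is disjoint from $E$. The numbers $d_k=|W_k'(z_k)|$ satisfy $d_0=1$ and $c\le d_{k+1}/d_k\le\kappa$. By Koebe's theorems, $W_k(B)$ lies in $D(z,Cd_k)$ and contains a disk of radius $d_k/C$. Here $c,C>0$ do not depend on $z$ or $k$.

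So there is $c'>0$ such that every disk $D(z,r)$ with $z\in\mathbb D$ and $r\le1$ contains a disk of radius $c'r$ disjoint from $E$. Then every blow-up of $E$ at a point of $E\cap\mathbb D$ has empty interior, contrary to Proposition 3.3. $\diamond$

Let $\epsilon>0$ be a small absolute constant, to be fixed in the next proof. By Koebe's distortion theorem there is $R\ge6^{10}$, with $R>100/\epsilon$, such that every univalent $S$ on $D(0,R)$ satisfies
$$|S'(w)/S'(0)-1|\le\epsilon/10\qquad\text{for }|w|\le100/\epsilon.\tag{6}$$
A *pencil* from $a$ to $b$, of *size* $r=|b-a|>0$, is a finite set of $K$-maps $S$ defined on $D(a,Rr)$, all with $S(a)=b$, such that:

(i) $d(a,K)<r$;

(ii) the directions $S'(a)/|S'(a)|$ are $\epsilon$-dense in the unit circle;

(iii) the numbers $\log|S'(a)|$ lie in $[-20\epsilon,20\epsilon]$ and differ from one another by at most $\epsilon$.

**Lemma 3.5.** *If $\epsilon$ is small enough, there is no pencil.*

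**Proof:** Suppose there is one. Conjugate by an affine map so that $a=0$ and $b=1$, and let $E$ be the image of $K$. Call the members of the pencil *letters*, and their compositions *words*. All implied constants below are absolute.

*Step 1: words approximate translations.* By (6) and (iii), a letter with direction $\lambda$ equals $1+\lambda w+O(\epsilon)$ on $D(0,20)$. The compositions of four maps $1+\lambda w$ with $|\lambda|=1$ are exactly the maps
$$w\mapsto1+e_1+e_2+e_3+e_4w,\qquad|e_i|=1 .$$
These include every translation $w+v$ with $|v|\le2$. By (ii), for each such $v$ there is a word $W_v$ of length four with
$$W_v(w)=w+v+O(\epsilon)\quad\text{on }D(0,10).\tag{7}$$
Its intermediate images lie in $D(0,20)$.

*Step 2: every letter has $\big|\log|S'(0)|\big|\le2\epsilon$.* If not, then by (iii) the numbers $\log|S'(0)|$ are all less than $-\epsilon$ or all greater than $\epsilon$. Let $D=D(0,10/\epsilon)$.

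In the first case, (6) gives $|S'|\le1-\epsilon/2$ on $D$. Since $S(0)=1$, each letter maps $D$ into $D$. By (7), $v\in W_v(\mathbb D)$ for all $v\in\mathbb D$. So the words of length four contradict Lemma 3.4.

In the second case, (6) shows that each $S^{-1}$ is defined on $D$, with derivative at most $1-\epsilon/2$ in modulus. Since $S^{-1}(1)=0$, it maps $D$ into $D$. By (7), $v\in W_{-v}^{-1}(\mathbb D)$ for all $v\in\mathbb D$. So the inverses of the words of length four contradict Lemma 3.4.

*Step 3: for each $z\in\mathbb D$ there is a pencil from some $a'$, of size $r'\le1/2$, with $|z-a'|<r'$.* Let $\theta=6^{-10}$. By (7), $W_{-z}$ vanishes at a point $a'=z+O(\epsilon)$. As $S$ runs over the letters, the maps
$$\tilde S=W_{z+\theta-1}\circ S\circ W_{-z}$$
all send $a'$ to the same point $b'=z+\theta+O(\epsilon)$. For small $\epsilon$, the size $r'=|b'-a'|$ lies in $[\theta/2,2\theta]$, and $|z-a'|<r'$.

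Take $y\in E\cap\mathbb D$. The point $W_{z-y}(y)$ lies in $E$ and is within $O(\epsilon)$ of $a'$. This gives (i).

The ratio $\tilde S'(a')/S'(0)$ does not depend on $S$. So (ii) and the second half of (iii) are inherited without loss. By Step 2 and (6),
$$\big|\log|\tilde S'(a')|\big|\le9(2\epsilon+\epsilon/5)<20\epsilon ,$$
which is the first half of (iii).

It remains to check the domains. Koebe's growth theorem gives $|S(w)|\le1+5|w|$ for $|w|\le R/2$. So a letter maps $D(0,\rho)$ into $D(0,6\rho)$ when $1\le\rho\le R/2$. Words of length nine are therefore defined on $D(0,6\theta R)$. This disk contains $D(a',Rr')$, since $|a'|<2\le2\theta R$.

*Step 4.* Fix $z\in\mathbb D$ and repeat Step 3, normalizing afresh each time. We obtain pencils from points $a_k$, of sizes $r_k\to0$, with $|z-a_k|<r_k$. By (i), $d(z,E)<2r_k$. Hence $\mathbb D\subset E$, a contradiction. $\diamond$

We now fix $\epsilon$ and put $m_0=\lceil100/\epsilon\rceil$.

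**Proposition 3.6.** *Suppose that the limit maps of a zoom include all real translations and a map $z\mapsto\omega z$ with $\omega\notin\mathbb R$. Then $\omega$ is a root of unity of order at most $m_0$.*

**Proof:** Since $\mathbb R+\omega\mathbb R=\mathbb C$, every map $\omega z+b$ with $b\in\mathbb C$ is a limit map.

Suppose $|\omega|\ne1$, and let $\omega'$ be whichever of $\omega^{\pm1}$ has modulus less than $1$. Choose finitely many maps $\omega'z+b_i$ whose images of $\mathbb D$ cover $\overline{\mathbb D}$. Choose a disk $D\supset\overline{\mathbb D}$ which they all map compactly into itself. These properties persist under small perturbation. For large $n$, the approximating $E_n$-maps or their inverses then contradict Lemma 3.4.

Suppose $|\omega|=1$ and that the order of $\omega$ is infinite or greater than $m_0$. Choose $J$ such that $1,\omega,\dots,\omega^J$ are $\epsilon/2$-dense in the circle. Take $E_n$-maps $S_n\to\omega z$ and $G_n\to z+1$. The map $S_n$ has a fixed point $a_n\to0$, and $d(a_n,E_n)\to0$. For large $n$, the maps $G_n\circ S_n^j$ with $0\le j\le J$ form a pencil from $a_n$ to $G_n(a_n)$, in the coordinate $A_n$. This contradicts Lemma 3.5. $\diamond$

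**Lemma 3.7.** *For a zoom as in Proposition 3.3(a) or (b), there are no $E_n$-maps of the form (1) with $Y(z)=cz^{d+1}$, $c\ne0$, $d\ge1$.*

**Proof:** Suppose there are. Put $X(z)=iz$ in case (a) and $X(z)=1$ in case (b). Then $X^t$ is a limit map for every real $t$, and $Y^t$ is one for $t\ge0$.

There is a point $w\neq0$ in the interior of $L$ at which $v=Y(w)/X(w)$ is real. This is clear in case (a). In case (b) we can take $w$ in the open half-plane contained in $L$, since there $\arg Y$ sweeps out an interval of length at least $2\pi$.

The field $Z=Y-vX$ vanishes at $w$. Its derivative $Z'(w)$ is $idv$ in case (a) and $(d+1)v/w$ in case (b). In both cases it is not real. Near $w$ and for small $t>0$, the limit map
$$g=X^{-vt}\circ Y^t=\mathrm{id}+tZ+O(t^2)$$
has a fixed point $w'=w+O(t)$, with multiplier $\omega=1+tZ'(w)+O(t^2)$. Fix $t$ so small that $w'\in L\setminus\{0\}$, $\omega\notin\mathbb R$, and $\omega$ is not a root of unity of order at most $m_0$.

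Let $M_k(z)=k(z-w')/X(w')$. As $k\to\infty$, we have $M_kgM_k^{-1}\to\omega z$ and $M_kX^{u/k}M_k^{-1}\to z+u$ for each real $u$. Let $n_k$ grow fast enough. Then, after extraction, $M_k\circ A_{n_k}$ is a zoom whose limit maps include $\omega z$ and all rational translations, hence all real translations. This contradicts Proposition 3.6. $\diamond$

**Proof of Theorem 3.1.** Let $\lambda=T'(x)$.

*The case $|\lambda|>1$.* Take a Koenigs coordinate for $T$, with derivative $1$ at $x$, onto a small disk $D(0,r)$. Let $E$ be the trace of $K$ in this coordinate. It is relatively closed, and if $z\in E$ and $|\lambda z|<r$ then $\lambda z\in E$.

For a zoom at $x$ given by Proposition 3.3 we have $E/s_n\to L$. After extraction, choose integers $k_n\to\infty$ with $\lambda^{k_n}s_n\to c\ne0$. Since $\lambda^{k_n}E\cap D(0,r)\subset E$, we get $cL\cap D(0,r)\subset E$. So $E$ contains a half-disk, which is impossible. Hence $|\lambda|=1$.

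*The case $x\ne0$.* Use the zoom of Proposition 3.3(b). The map $\lambda z$ is a limit map. Either $\lambda=\pm1$ or Proposition 3.6 applies, so $\lambda$ has finite order $m\le m_0$. If $T^m\ne\mathrm{id}$, write $T^m(z)=z+c(z-x)^{d+1}+\cdots$ with $c\neq0$. Then
$$A_nT^mA_n^{-1}(z)=z+cs_n^dz^{d+1}+O(|s_n|^{d+1})$$
locally uniformly. Along a subsequence on which $s_n/|s_n|$ converges, this contradicts Lemma 3.7.

*The case $x=0$.* Suppose $T$ does not commute with $f$. By Lemma 2.4, $\chi^{-1}T\chi(z)=\lambda z(1+cz^d+\cdots)$ with $c\neq0$ and $d\ge1$. In the coordinate given by a high truncation of $\chi$,
$$f(z)=e^{2\pi i\alpha}z+O(z^{2d+3}),\qquad T(z)=\lambda z\,(1+cz^d+O(z^{d+1})).$$
Put $s_n=q_n^{-1/(d+1)}$. The points $j\alpha$ with $0\le j<q_n$ are $2/q_n$-dense modulo $1$. So there is $0\le j_n<q_n$ with $\lambda e^{2\pi ij_n\alpha}=1+O(s_n^{d+1})$.

On any disk of radius $O(s_n)$ about $0$, one step of $f$ differs from the rotation by $O(s_n^{2d+3})$. By induction, the first $q_n$ iterates differ from those of the rotation by $O(q_ns_n^{2d+3})=O(s_n^{d+2})$. Therefore
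$$f^{j_n}\circ T(z)=z+cz^{d+1}+O(s_n^{d+2})\qquad\text{for }z=O(s_n).$$
The same formula holds in the original coordinate, since the change of variable is tangent to the identity. Rescaling by $s_n$ gives $E_n$-maps $z+s_n^d(cz^{d+1}+O(s_n))$, contrary to Lemma 3.7.

The last assertion of the Theorem follows from (b) when $x\ne0$, and from (a) and Lemma 2.4 when $x=0$. $\diamond$

In the next two theorems, $f_1,f_2$ are nonlinearizable irrationally indifferent germs with fixed points $x_1,x_2$, multipliers $\lambda_1,\lambda_2$ and hedgehogs $K_1,K_2$. No relation between $x_1$ and $x_2$ is assumed.

**Theorem 3.8.** *Let $\phi$ be a holomorphic germ at $x_1$, of local degree $d\ge1$, such that $\phi^{-1}(K_2)$ and $K_1$ coincide near $x_1$. Then $\phi(x_1)=x_2$, and $\phi\circ f_1=g\circ\phi$ for a germ $g$ which commutes with $f_2$. Moreover $g=f_2$ if and only if $\lambda_2=\lambda_1^d$.*

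*In particular, $f_1$ and $f_2$ are holomorphically conjugate if and only if $\lambda_1=\lambda_2$ and some hedgehog of $f_1$ is carried onto a hedgehog of $f_2$ by a map univalent near it, with no condition on the fixed points.*

**Proof:** Choose local coordinates in which $\phi(\zeta)=\zeta^d$. The rotation $\zeta\mapsto e^{2\pi i/d}\zeta$ preserves $K_1$ near $x_1$, so it commutes with $f_1$ by Theorem 3.1(a). Hence $f_1(\zeta)=\zeta u(\zeta^d)$, and $g(w)=w\,u(w)^d$ satisfies $\phi\circ f_1=g\circ\phi$.

The germ $g$ fixes $\phi(x_1)\in K_2$ and sends nearby points of $K_2$ into $K_2$. Its multiplier $\lambda_1^d$ has modulus one and infinite order. Theorem 3.1 forces $\phi(x_1)=x_2$, and shows that $g$ commutes with $f_2$. By Lemma 2.4, $g=f_2$ exactly when their multipliers agree.

This also proves the "if" part of the last statement. For the "only if" part, a conjugacy maps small hedgehogs onto hedgehogs. $\diamond$

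**Theorem 3.9.** *(a) If $K_1$ and $K_2$ coincide in a neighbourhood of $x_1$, then $x_1=x_2$ and $f_1$ commutes with $f_2$.*

*(b) Let $K$ be a hedgehog of $f$. For $x\in K$, let $\mathrm{Aut}(K,x)$ be the group of conformal germs which fix $x$ and preserve the germ of the set $K$ at $x$. If $x\ne0$, this group is cyclic of order at most $m_0$. If $x=0$, it is an infinite subgroup of the centralizer of $f$.*

*(c) Every map $T$ which is univalent near $K$ and satisfies $T(K)=K$ fixes $0$ and commutes with $f$.*

**Proof:** For (a), take $\phi=\mathrm{id}$ in Theorem 3.8.

For (b), Theorem 3.1 applies to each element of the group or to its inverse. So the multiplier embeds $\mathrm{Aut}(K,x)$ in the unit circle. If $x\ne0$, the image consists of roots of unity of order at most $m_0$. If $x=0$, the group contains $f$ and commutes with it.

For (c), Theorem 3.8 with $\phi=T$ gives $T(0)=0$, and (b) applies. $\diamond$

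The last result shows that in Theorem 3.8, holomorphy of $\phi$ cannot be replaced by holomorphy to infinite order along the hedgehog. Let $\mathcal T$ be the compact metrizable space of sequences $t=(t_k)_{k\ge1}$ in $\overline{\mathbb D}$, with the product topology.

**Theorem 3.10.** *Let $K$ be a hedgehog of a nonlinearizable germ $f$. There is a continuous family $(\phi_t)_{t\in\mathcal T}$ of $C^\infty$ quasiconformal diffeomorphisms of $\mathbb C$ fixing $0$, with $\phi_0=\mathrm{id}$, such that:*

*(a) $\bar\partial\phi_t$ vanishes to infinite order at every point of $K$;*

*(b) $g_t=\phi_t\circ f\circ\phi_t^{-1}$ is a nonlinearizable holomorphic germ with rotation number $\alpha$, and $\phi_t(K)$ is a hedgehog of $g_t$;*

*(c) for each germ $g$, the set of $t$ for which $g_t$ is holomorphically conjugate to $g$ is meagre in $\mathcal T$.*

*In particular, the germs $g_t$ lie in uncountably many holomorphic conjugacy classes.*

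**Proof:** *Step 1: orbits which pass close to $0$ and escape.* Take a smooth Jordan domain $U'\supset K$ with $f^{\pm1}$ univalent near $\overline{U'}$. Adjoin to $K$ the hedgehog given by Theorem 2.2(a), and fill in the bounded complementary components. This gives a hedgehog $K'\supset K$ which meets $\partial U'$. Let $U$ be a neighbourhood of $K$ with $\overline U\subset U'$.

Since $K'$ has empty interior, Theorem 2.2(c) gives points $a_k\in K'$, with $a_k\to0$, whose orbits leave $\overline U$. By the recurrence in Lemma 3.2, applied to $K'$, they leave $\overline U$ in both forward and backward time.

Let $\{f^j(a_k):-l<j<l'\}$ be the maximal orbit segment through $a_k$ in $\overline U$, where $l,l'$ depend on $k$. Its points are distinct and lie outside $K$. We may assume that $a_k$ has least modulus among them. Choose a closed disk $B_k$ centered at $a_k$, of radius less than $|a_k|/10$, so small that:

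- the sets $f^j(B_k)$, $-l<j<l'$, are pairwise disjoint and lie in $U'\setminus K$;
- those with $j\neq0$ miss the segment $[0,a_k]$ and the doubled disk $2B_k$;
- $f^{-l}(B_k)$ and $f^{l'}(B_k)$ miss $\overline U$.

Let $\Sigma_k=\bigcup_{-l<j<l'}f^j(B_k)$.

*Step 2: the family.* Take a smooth function $\mu_k\ge0$, not identically zero, supported in $B_k$. Extend it to $\Sigma_k$ by the rule
$$\mu_k(f(z))\,\overline{f'(z)}=\mu_k(z)\,f'(z),$$
and by zero elsewhere. By the choice of $B_k$, this rule holds on all of $U\cap f^{-1}(U)$. Scale $\mu_k$ so that $\|\mu_k\|_{C^k}\le2^{-k-1}$.

The coefficient $\mu_t=\sum t_k\mu_k$ is smooth, bounded by $1/2$, and supported in $\overline{U'}$. It vanishes to infinite order on $K$ and depends continuously on $t$ in the $C^\infty$ topology. Let $\phi_t$ be the quasiconformal solution of $\bar\partial\phi=\mu_t\,\partial\phi$ fixing $0$ and $1$. By the regularity and continuity theorem for the Beltrami equation [Ea-Sc], $\phi_t$ is a smooth diffeomorphism and depends continuously on $t$ in $C^\infty_{\rm loc}$. This gives (a).

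The invariance of $\mu_t$ makes $g_t$ holomorphic near $\phi_t(K)$. Its multiplier is that of $f$, because $D\phi_t(0)$ is complex linear. It is nonlinearizable, since otherwise $f$ would have arbitrarily small invariant neighbourhoods of $0$ and so be linearizable. This gives (b).

*Step 3: reduction of (c) to one parameter.* Fix $g$ and an integer $M\geq1$. Let $Z_M$ be the set of $t$ for which there is a univalent $H:D(0,1/M)\to D(0,M)$ with
$$H(0)=0,\qquad|H'(0)|\ge1/M,\qquad H\circ g_t=g\circ H\ \text{ near }0 .$$
By Montel's theorem $Z_M$ is closed. It suffices to show that it has empty interior.

Suppose not. Then there is a finitely supported $t$ such that $t+\tau\mathbf e_k\in Z_M$ for all large $k$ and all $|\tau|\le1$, where $\mathbf e_k$ is the $k$-th coordinate vector. Choose corresponding maps $H_\tau$ and put
$$v_\tau=H_\tau\circ\phi_{t+\tau\mathbf e_k}.$$
By the compactness of $\mathcal T$ and Cauchy's estimates, there are a disk $D$ about $0$ and a constant $c_0>0$, independent of $k$ and $\tau$, such that on $D$ the map $v_\tau$ is defined and
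$$|v_\tau|\le M,\qquad\left|\frac{\partial v_\tau}{\partial v_\tau(0)}-1\right|\le\frac14,\qquad c_0\le|\partial v_\tau(0)|\le\frac1{c_0} .$$
Shrink $D$ so that it misses the support of $\mu_t$. Now fix a large $k$ with $2B_k\subset D$, and let $\Gamma=\partial(2B_k)$.

On $D$ we have $\bar\partial v_\tau=\tau\mu_k\,\partial v_\tau$. Stokes' formula gives
$$\int_\Gamma(v_\tau-v_\sigma)\,dv_\sigma=\iint_{2B_k}dv_\tau\wedge dv_\sigma=(\sigma-\tau)\iint_{B_k}\mu_k\,\partial v_\tau\,\partial v_\sigma\;dz\wedge d\bar z .$$
Since $\mu_k\ge0$ on $B_k$, the bounds above keep the last integral away from $0$. So there is a constant $C$ with
$$|\tau-\sigma|\le C\max_\Gamma|v_\tau-v_\sigma|\qquad\text{for all }\tau,\sigma\in\overline{\mathbb D}.\tag{8}$$

*Step 4: a dimension count.* Let $G$ be the component of $D\setminus\Sigma_k$ containing $0$. By the choice of $B_k$, it contains $\Gamma$. Each $v_\tau$ is holomorphic on $G$ and conjugates $f$ to $g$ near $0$. So $v_0^{-1}\circ v_\tau$ commutes with $f$. By Lemma 2.4,
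$$v_\tau=v_0\circ\chi\big(c(\tau)\,\chi^{-1}\big),\qquad|c(\tau)|=1,$$
as formal series.

Let $\pi:\mathbb D\to G$ be a universal covering with $\pi(0)=0$. Choose $\varrho<1$ with $\Gamma\subset\pi(\{|\zeta|\le\varrho\})$. Then
$$v_\tau(\pi(\zeta))=\sum_{n\ge1}P_n(c(\tau))\,\zeta^n,\qquad|P_n(c(\tau))|\le M,$$
where $P_n$ is a polynomial of degree at most $n$ which does not depend on $\tau$.

Let $N$ be large and $\eta=\varrho^N$. On the unit circle, consider the nonconstant functions among $\operatorname{Re}P_n$ and $\operatorname{Im}P_n$ for $n\le N$. Each takes any given value at most $2N$ times. Cut the circle at every point where one of them takes a value in $\eta\mathbb Z\cap[-M,M]$. This divides the circle into $O(N^2/\eta)$ points and arcs.

If $c(\tau)$ and $c(\sigma)$ lie in the same piece, then $|P_n(c(\tau))-P_n(c(\sigma))|\le2\eta$ for $n\le N$. Hence
$$\max_\Gamma|v_\tau-v_\sigma|\le\frac{2\eta+2M\varrho^N}{1-\varrho}=O(\eta).$$
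By (8), the parameter disk $\overline{\mathbb D}$ is covered by $O(N^2/\eta)$ sets of diameter $O(\eta)$. Its area is therefore $O(N^2\varrho^N)$, which tends to $0$. This contradiction proves (c). The final assertion follows from Baire's theorem. $\diamond$

## 4. Acknowledgements.

Several ideas used above come from earlier work.

- Lemma 3.2 adapts the Denjoy–Yoccoz lemma [Yo2] and Pérez-Marco's use of the maximum principle inside quasi-invariant curves ([PM3], [PM4]).
- The normal form and the scale $q_n^{-1/(d+1)}$ in the case $x=0$ are those of [Bi1], where the argument is credited to Chéritat. The passage from symmetries to conjugacy invariants also follows [Bi1].
- Extracting flows from maps close to the identity is a method of Nakai [Na] and Loray–Rebelo [Lo-Re]. Levin [Le] studied local symmetries of Julia sets in a similar spirit.
- Lemma 3.4 is the covering argument familiar from blenders [Bo-Di]. The refinement of scales in Lemma 3.5 was suggested by the Solovay–Kitaev algorithm [Da-Ni].
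- Invariant Beltrami coefficients were applied to nonlinearizable germs in [Bi2]. Degree bounds for Taylor coefficients are used to prove divergence in [PM6].
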